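# The multiplicity formula for automorphic forms on $\mathrm G_2$ with a generic parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\psi$ be an isobaric sum of unitary cuspidal representations, of total dimension $7$, over a number field. We determine all the discrete automorphic representations of any form of $\mathrm G_2$ which lift weakly to $\psi$, together with their multiplicities. This proves Arthur's multiplicity formula for every generic parameter of $\mathrm G_2$, including those which do not come from endoscopy. It also shows that $\psi$ comes from the discrete spectrum of the split group exactly when almost all its Satake parameters lie in $\mathrm G_2(\mathbb C)$ and its cuspidal constituents have one of two explicit shapes.

## Introduction

Let $F$ be a number field with adèle ring $\mathbb A$. For an octonion $F$-algebra $C$, let $G_C$ be its automorphism group, written $G$ when $C$ is split. The dual group is $\widehat G=\mathrm G_2(\mathbb C)$, and $\rho$ denotes its $7$-dimensional representation.

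A *generic parameter* is an isobaric sum $\psi=\psi_1\boxplus\dots\boxplus\psi_r$ of unitary cuspidal representations of general linear groups. We write $\psi_v$ for its Langlands parameter at the place $v$. It is *of type $\mathrm G_2$* if it has dimension $7$ and almost all its Satake parameters meet $\rho(\widehat G)$. We then let $L^2_\psi(G_C)$ be the sum of the discrete automorphic representations $\pi$ of $G_C$ such that $\rho(c(\pi_v))=c(\psi_v)$ for almost all $v$.

Borrowing a term from Chenevier [Ch], we say that $\psi$ has *Witt index $0$* if the $\psi_i$ are distinct, selfdual and orthogonal. A parameter of type $\mathrm G_2$ is *discrete* in the two following cases, in each of which we attach to it a finite group $S_\psi$.

- $\psi$ has Witt index $0$. Then $S_\psi\subset\{\pm1\}^r$ consists of $1$ and of the $s$ such that $\boxplus_{s_i=1}\psi_i$ has dimension $3$ and determinant $1$ (see Lemma 1.5).
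- $\psi=1\boxplus\tau\boxplus\tau^\vee$ with $\tau$ cuspidal on $\mathrm{GL}_3$. Then $S_\psi$ is $\mathfrak S_3$ if $\tau$ is selfdual, and $\mathbb Z/3\mathbb Z$ otherwise.

A local parameter $\varphi$ with values in $\widehat G$ has a packet $\Pi_\varphi$ of representations of $G_C(F_v)$, due to Gan and Savin [GS] when $v$ is finite. Each $\pi\in\Pi_\varphi$ carries an irreducible representation $\eta_\pi$ of the component group of the centralizer of $\varphi$.

**Theorem A.** *Let $C$ be an octonion $F$-algebra and $\psi$ a generic parameter of type $\mathrm G_2$.*

*(i) If $\psi$ is not discrete, then $L^2_\psi(G_C)=0$.*

*(ii) If $\psi$ is discrete, then for every place $v$ we have $\psi_v=\rho\circ\varphi_v$ for a unique parameter $\varphi_v$ of $G$. There is a natural morphism $s\mapsto s_v$ from $S_\psi$ to the centralizer of $\varphi_v$, and*
$$L^2_\psi(G_C)\simeq\bigoplus_{\pi\in\otimes'_v\Pi_{\varphi_v}} m_\psi(\pi)\,\pi,\qquad m_\psi(\pi)=\frac1{|S_\psi|}\sum_{s\in S_\psi}\prod_v\operatorname{tr}\eta_{\pi_v}(s_v).$$

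The principal case is that of a cuspidal $\psi$. Recall from [GS] that $\dim\eta_\pi\le2$, and that equality can occur only at a finite place with $\rho\circ\varphi=1\oplus\tau\oplus\tau$ and $\tau$ irreducible.

**Corollary B.** *Let $\psi$ be a cuspidal representation of $\mathrm{GL}_7(\mathbb A)$ of type $\mathrm G_2$. Then all its local parameters factor through $\widehat G$. For any $C$, every $\pi\in\otimes'_v\Pi_{\varphi_v}$ is cuspidal automorphic, with multiplicity $2^n$, where $n$ is the number of places with $\dim\eta_{\pi_v}=2$. No other discrete automorphic representation of $G_C$ lifts weakly to $\psi$.*

A weak lift to $\psi$ is thus compatible with the local correspondence at every place. We also obtain a Jacquet–Langlands correspondence. A representation of an anisotropic $G_C$ with cuspidal parameter transfers to $G$ with the same multiplicity, and its components at the definite places may be replaced by any discrete series with the same infinitesimal characters.

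**Corollary C.** *A globally generic cuspidal representation of $G(\mathbb A)$ has multiplicity one in the whole discrete spectrum. It is the only discrete automorphic representation in its near equivalence class whose local components are all generic.*

Here is what was known. Chenevier proved the first assertion of Corollary B at the finite places, for $F$ totally real and $\psi$ regular algebraic [Ch, Thm. E]. In [Ch, §6] he predicted it in general, along with the existence of some $\pi$ lifting to $\psi$. Hundley and Liu [HL] constructed such a $\pi$. The multiplicity formula for $\mathrm G_2$ was first studied for non-tempered parameters, beginning with [GGJ].

The closest work is that of Takanashi [Ta]. He proves the ordinary and the triality-twisted character identities for $p$-adic $\mathrm G_2$. For the split group, he also proves the multiplicity formula for parameters coming from cuspidal representations of $\mathrm{PGL}_3$, and an analogous one for discrete generic parameters coming from $\mathrm{SO}_4$. We use his local results and his formula for $\mathrm{PGL}_3$. What is new in Theorem A is the non-endoscopic case, assertion (i), the anisotropic forms, and the fact that a condition on Satake parameters suffices.

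The plan of comparing $G$ with the triality-twisted $\mathrm{PGSO}_8$ is modelled on Arthur's book [Ar13] and appears in [Ga], where a project of Gan, Shin and Takanashi on the subject is announced. The same comparison is used in [DPW] to obtain a coarse decomposition without multiplicities.

The proof has three steps. We first show that every $\psi$ of type $\mathrm G_2$ and Witt index $0$ comes from some cusp form on $G$. This is an automorphic counterpart of the Witt index $0$ case of [Ch, Thm. C], with orders of poles in place of dimensions of invariants. We then show that the $\psi$-part of the stable trace formula of $G$ is a multiple $c\,\Theta_\psi$ of a single stable character. Finally, the integrality of multiplicities determines $c$ modulo $\mathbb Z$, so that a rough bound, read off from the twisted trace formula, determines $c$. In this way we need neither a twisted intertwining relation nor the exact twisted character identities at the real places.

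We do not treat non-generic parameters, and we do not prove that every tempered cuspidal representation of $G_C$ has a weak lift to $\mathrm{GL}_7$. We rely on the preprints [Ta] and [CG], and on [Ar13] and [MW16], whose remaining hypotheses are established in [AGIKMS] and [HD].

## 1. Preliminaries on generic parameters

**1.1. Poles of $L$-functions.** We apply tensor operations to families of Satake parameters, and identities between such families are meant at almost all places. If the partial $L$-function of a family $X$ is meromorphic at $s=1$, we let $\mathrm t(X)$ be the order of its pole there. We use the following facts.

(a) An isobaric representation is determined by its family. For $\psi$ generic and $\mu$ unitary cuspidal, $\mathrm t(\psi\otimes\mu^\vee)$ is the multiplicity of $\mu$ in $\psi$. The exponents of $\psi_v$ have absolute value $<1/2$ [JS].

(b) For a unitary character $\chi$, the numbers $\mathrm t(\Lambda^2\mu\otimes\chi)$ and $\mathrm t(\mathrm{Sym}^2\mu\otimes\chi)$ are defined and $\ge0$ [Sha]. Hence a selfdual $\psi$ has Witt index $0$ if and only if $\mathrm t(\Lambda^2\psi)=0$, and then $\mathrm t(\mathrm{Sym}^2\psi)=r$.

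(c) The operations $\mathrm{Ad}$ on $\mathrm{GL}_2$, $\boxtimes$ on $\mathrm{GL}_2\times\mathrm{GL}_2$ and $\Lambda^2$ on $\mathrm{GL}_4$, as well as cyclic base change and induction, preserve generic parameters [GJ, Ra, Ki, AC]. For $\pi$ cuspidal on $\mathrm{GL}_2$, the parameter $\mathrm{Ad}\,\pi$ has Witt index $0$, does not contain $1$, and determines $\pi$ up to twist. It contains a character $\epsilon$ exactly when $\pi$ is induced from the quadratic field of $\epsilon$.

(d) A parameter of Witt index $0$, dimension $n$ and determinant $1$ comes from a cuspidal representation of the split group with dual $\mathrm{SO}_n(\mathbb C)$ [Ar13, Prop. 8.3.2]. This representation extends to the similitude group [Ch, Prop. A.1]. For $n=3,4,6$ the parameter is therefore of the form
$$\mathrm{Ad}\,\pi,\qquad \pi_1\boxtimes\pi_2\ \ (\det\pi_1\det\pi_2=1),\qquad \Lambda^2U\otimes\chi^{-1}\ \ (\chi^2=\det U),$$
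with $\pi,\pi_i,U$ cuspidal.

Let $\psi$ be of type $\mathrm G_2$. It is selfdual of determinant $1$, and it satisfies the identity studied in [Ch]:
$$\Lambda^3\psi=\psi+\mathrm{Sym}^2\psi.\tag{1.1}$$
For semisimple $g\in\widehat G$, the eigenvalues of $\rho(g)$ are $1,x^{\pm1},y^{\pm1},z^{\pm1}$ with $xyz=1$. It follows that
$$\text{if $\rho(g)$ has the eigenvalue $-1$, then $1\oplus\rho(g)$ is conjugate to its opposite.}\tag{1.2}$$

Let $X(\psi)$ be the group of characters $\chi$ such that $(1\boxplus\psi)\otimes\chi=1\boxplus\psi$. Its nontrivial elements are constituents of $\psi$. By (1.2), it contains every quadratic $\epsilon$ such that $c(\psi_v)$ has the eigenvalue $-1$ for almost all $v$ with $\epsilon_v\ne1$. In particular it contains the determinant of every selfdual constituent of $\psi$.

We shall often use Griess's theorem [Gr, Thm. 1]: two semisimple morphisms to $\widehat G$ are conjugate as soon as their compositions with $\rho$ are isomorphic. It gives the uniqueness of $\varphi_v$ in Theorem A.

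**1.2. Parameters of $\mathrm{SO}_4$.** The centralizer of an involution of $\widehat G$ is $\mathrm{SO}_4(\mathbb C)=(\mathrm{SL}(V_1)\times\mathrm{SL}(V_2))/\pm1$, and $\rho$ restricts to it as $\mathrm{Sym}^2V_1\oplus V_1\otimes V_2$.

A *parameter of $\mathrm{SO}_4$* will be a pair $\psi'=(A,B)=(\mathrm{Ad}\,\pi_1,\pi_1\boxtimes\pi_2)$, where the $\pi_i$ are generic parameters of dimension $2$ with inverse determinants. Its *image* is $A\boxplus B$. We have $\Lambda^2B=\mathrm{Ad}\,\pi_1+\mathrm{Ad}\,\pi_2$, so $B$ has Witt index $0$ exactly when both $\pi_i$ are cuspidal. We then call $\psi'$ *discrete*.

The pair determines a local parameter $\varphi'_v$ with values in $\mathrm{SO}_4(\mathbb C)$. Indeed, $B_v$ determines it up to the exchange of $V_1$ and $V_2$. If this exchange preserves $A_v$, then $\pi_{2,v}$ is a twist of $\pi_{1,v}$, and the exchange preserves $\varphi'_v$.

**Lemma 1.3.** *(i) If $A\boxplus B$ is of type $\mathrm G_2$ and Witt index $0$, with $\dim A=3$ and $\det A=1$, then $(A,B)$ is a discrete parameter of $\mathrm{SO}_4$.*

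*(ii) The only parameters of $\mathrm{SO}_4$ with second member $B=\pi_1\boxtimes\pi_2$ are $(\mathrm{Ad}\,\pi_1,B)$ and $(\mathrm{Ad}\,\pi_2,B)$.*

*Proof.* Let $A_0,A_1,A_2$ be adjoint lifts of cuspidal representations such that the virtual family $(A_0-A_1)\otimes(A_0-A_2)$ vanishes. We claim that $A_0$ is $A_1$ or $A_2$. If $m_i(\mu)\in\{0,1\}$ is the multiplicity of $\mu$ in $A_i$, applying $\mathrm t$ gives
$$\sum_\mu(m_0(\mu)-m_1(\mu))(m_0(\mu)-m_2(\mu))=0.$$
Every term is $\geq0$, so each constituent of $A_0$ occurs in $A_1$ or $A_2$. One of these two then shares with $A_0$ a subsum of dimension $\ge2$. It equals $A_0$, since both have determinant $1$.

In (i), use (d) to write $A=A_0$ and $B=\pi_1\boxtimes\pi_2$, and set $A_i=\mathrm{Ad}\,\pi_i$. As $\mathrm{Sym}^2B=1+A_1\otimes A_2$, identity (1.1) reduces to the hypothesis of the claim.

In (ii), let $(A_0,B)$ be a parameter. At each place, $A_0$ agrees with $A_1$ or $A_2$, so the claim settles the discrete case. Otherwise $\Lambda^2B$ is the sum of a parameter $1\boxplus\chi\boxplus\chi^{-1}$ and of another one, which either has the same form or has Witt index $0$ and does not contain $1$. Such a decomposition is unique. $\square$

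**Proposition 1.4.** *Let $\psi$ be of type $\mathrm G_2$.*

*(i) If $\psi$ has Witt index $0$, it does not contain $1$.*

*(ii) If $\psi=\epsilon\boxplus V$ has Witt index $0$, with $V$ cuspidal of dimension $6$, then its base change to the quadratic field $E$ of $\epsilon$ is $1\boxplus\tau\boxplus\tau^\vee$ with $\tau$ cuspidal.*

*(iii) If $\psi=1\boxplus\tau\boxplus\tau^\vee$ with $\tau$ cuspidal, then $\det\tau=1$.*

*Proof.* (i) Assume $\psi$ contains $1$. Then $1$ is the only character occurring twice in $1\boxplus\psi$, so $X(\psi)=1$. All the constituents thus have determinant $1$. None has dimension $2$, and only one is a character. There remain two cases.

Suppose $\psi=A\boxplus A'\boxplus1$ with $A,A'$ cuspidal of dimension $3$. Lemma 1.3 gives $A=\mathrm{Ad}\,\pi_1$ and $A'\boxplus1=\pi_1\boxtimes\pi_2$. Then $\pi_2=\pi_1^\vee$ and $A'=A$, which is absurd.

Suppose $\psi=1\boxplus V$ with $V$ cuspidal, and write $V=\Lambda^2U\otimes\chi^{-1}$. Then $\Lambda^3V$ is the sum of $\mathrm{Sym}^2U\otimes\chi^{-1}$ and its dual. So $\mathrm t(\Lambda^3\psi)=\mathrm t(\Lambda^3V)+\mathrm t(\Lambda^2V)\le2$, whereas (1.1) gives $3$.

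(ii) We have $1\ne\epsilon\in X(\psi)$, so $V\otimes\epsilon=V$. Hence $\psi_E=1\boxplus\tau\boxplus\tau'$ with $\tau,\tau'$ cuspidal, distinct and Galois conjugate. By (i) over $E$ they are not selfdual, so $\tau'=\tau^\vee$.

(iii) Set $\omega=\det\tau$ and $x=1+\tau+\mathrm{Sym}^2\tau$. As in the Witt index $3$ case of [Ch], identity (1.1) becomes $x+x^\vee=\omega^{-1}x+\omega x^\vee$. So $\mathrm t(\omega^{-1}x)>0$, and either $\omega=1$ or $\tau=\tau^\vee\otimes\omega$. In the second case, taking determinants gives $\omega=1$ again. $\square$

Let $\psi$ be of type $\mathrm G_2$ and Witt index $0$. By Lemma 1.3, the parameters of $\mathrm{SO}_4$ with image $\psi$ are the $\psi'_s=(A_s,B_s)$, for $s\in S_\psi-\{1\}$, where $A_s=\boxplus_{s_i=1}\psi_i$.

For a discrete parameter $(A,B)$, let $Z_B$ be the group of sign vectors, indexed by the constituents of $B$, whose $-1$ part has even dimension.

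**Lemma 1.5.** *The set $S_\psi$ is a group, and $|Z_{B_s}|=|S_\psi|$ for $s\neq1$. If $S_\psi\ne1$, then for each $v$ we have $\psi_v=\rho\circ\varphi_v$, and there is a morphism $s\mapsto s_v$ to the centralizer of $\varphi_v$ such that $(\varphi_v,s_v)$ is conjugate to $(\varphi'_{s,v},-1)$ for all $s\ne1$.*

*Proof.* Fix $s\ne1$. Suppose there is another $s'\ne1$. Then $A_s$ and $A_{s'}$ share at most a character, and they do share one, since otherwise $B_s=A_{s'}\boxplus1$. So $B_s$ has a subsum of dimension $2$. If $B_s$ has no such subsum, we therefore have $S_\psi=\{1,s\}$ and $|Z_{B_s}|=2$, and the lemma is clear.

Assume $B_s=P\boxplus P'$ with $\dim P=2$, and set $\epsilon=\det P=\det P'$. As $\Lambda^2B_s$ contains $\epsilon$ twice, both $\pi_i$ are induced from the field of $\epsilon$. So $\psi'_s$ comes from a morphism $\Phi:W_F\to\mathrm{SO}_4(\mathbb C)\subset\widehat G$, and all the $\psi_i$ have dimension $\le2$.

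The same then applies to every $s'\neq1$, and by Griess's theorem the resulting morphisms to $\widehat G$ are conjugate. The centralizer of $\Phi$, which is a subgroup of $\{\pm1\}^r$, thus contains $S_\psi$. It equals $S_\psi$ by the description of involutions in §1.2. Being abelian, it is also the centralizer of $\Phi$ in $\mathrm{SO}_4(\mathbb C)$, which is $Z_{B_s}$. We take for $\varphi_v$ the restriction of $\Phi$. $\square$

**Lemma 1.6.** *Let $(A,B)$ be a discrete parameter of $\mathrm{SO}_4$ such that $1\boxplus A\boxplus B$ does not have Witt index $0$. Then no other discrete parameter has the same image. The same holds for local parameters.*

Locally, Witt index $0$ means a sum of distinct irreducible orthogonal representations.

*Proof.* If $B$ contains a character $\epsilon$, then $B=\epsilon\otimes(1\boxplus A)$. If moreover $\epsilon$ occurs in $1\boxplus A$, then $B=1\boxplus A$. Let $N$ be the common part of $A$ and $B$, that is, the sum of the constituents occurring twice in the image. The hypothesis and the preceding remark show that $\dim N\ge2$. So $A$ is $N$ or $N\boxplus\det N$. $\square$

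## 2. An existence theorem

**Theorem 2.1.** *If $\psi$ is of type $\mathrm G_2$ and Witt index $0$, then $L^2_\psi(G)\ne0$.*

*Proof.* By [HL], a cuspidal representation of type $\mathrm G_2$ whose exterior cube $L$-function has a pole at $s=1$ is the weak lift of a cuspidal representation of $G$. By (1.1), this settles the case $r=1$. Assume $r\ge2$.

By §1.1 (d), there is a cuspidal representation $\sigma$ of $\mathrm{GSp}_6$, with unitary central character $\omega$, whose restriction to $\mathrm{Sp}_6$ has parameter $\psi$. Its Satake parameters have the form $\lambda_vc_v$, where $c_v\in\widehat G\subset\mathrm{Spin}_7(\mathbb C)$ and $\lambda_v$ is a scalar with $\lambda_v^2=c(\omega_v)$.

By Chenevier and Gan [CG], a cuspidal representation of $\mathrm{GSp}_6$ with generic standard parameter has a weak spin lift to $\mathrm{GL}_8$. Let $\Sigma$ be the isobaric lift of $\sigma$. Its family is $\lambda_v(1\oplus\rho(c_v))$, so
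$$\Sigma^\vee\otimes\omega=\Sigma,\qquad\Sigma\otimes\Sigma^\vee=(1+\psi)^{\otimes2},\qquad\Lambda^2\Sigma\otimes\omega^{-1}=\Lambda^2(1+\psi).\tag{2.1}$$
The $L$-function of the second family has no pole in $\operatorname{Re}s>1$, so the constituents of $\Sigma$ are unitary. By Proposition 1.4 (i), $1\boxplus\psi$ has Witt index $0$. Applying $\mathrm t$ to (2.1), we see that $\Sigma$ has $r+1$ distinct constituents $\Sigma_j$, with $\Sigma_j^\vee\otimes\omega=\Sigma_j$ and $\mathrm t(\Lambda^2\Sigma_j\otimes\omega^{-1})=0$.

We claim that some $\Sigma_j$ has odd dimension. Otherwise the dimensions are $(2,2,2,2)$ with $r=3$, or $(2,2,4)$ with $r=2$.

Let $\Sigma_j$ have dimension $2$. The character $\epsilon_j=\omega^{-1}\det\Sigma_j$ has order $2$, and $\Sigma_j\otimes\epsilon_j=\Sigma_j$. At almost all places where $\epsilon_j$ is nontrivial, the eigenvalues of $\Sigma_j$ are therefore $\pm\lambda_v$, so $\rho(c_v)$ has the eigenvalue $-1$. Hence $\epsilon_j\in X(\psi)$. As $r\le3$, the elementary $2$-group $X(\psi)$ has order $\le2$, so all the $\epsilon_j$ are equal to one character $\epsilon$.

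*Case $r=3$.* We have $\mathrm t(\Lambda^2\Sigma\otimes\omega^{-1}\epsilon)\ge4$. On the other hand, $\mathrm t(\Lambda^2(1+\psi)\otimes\epsilon)$ is at most the number of orbits of the twist by $\epsilon$ on the four constituents of $1\boxplus\psi$. This number is $\le3$, since $1$ and $\epsilon$ are exchanged. This contradicts (2.1).

*Case $r=2$.* We are in the situation of Proposition 1.4 (ii). The two constituents of dimension $2$ are induced from characters $\chi_1,\chi_2$ of $E$, whose conjugates are $\omega_E\chi_i^{-1}$. By §1.1 (c), the family $\Xi=\Lambda^2\Sigma_E\otimes\omega_E^{-1}$ is that of a generic parameter over $E$. It has a constituent of dimension $2$ or $4$, namely a twist of a constituent of the base change of the third $\Sigma_j$. It also contains $\mu=\chi_1\chi_2\omega_E^{-1}$, and $\mu\ne1$ because the $\Sigma_j$ are distinct. By (2.1),
$$\Xi=1+2\tau+2\tau^\vee+\Lambda^2\tau+\Lambda^2\tau^\vee+\tau\otimes\tau^\vee .$$
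From $\mathrm t(\Xi\otimes\mu^{-1})>0$ we get $\tau\otimes\mu=\tau$. So $\tau$ is induced from a character of a cyclic cubic extension of $E$, and $\tau\otimes\tau^\vee$ is a sum of three such induced representations. All the constituents of $\Xi$ then have dimension $1$ or $3$, a contradiction.

Choose now $\Sigma_j$ of dimension $2k+1$, and set $\chi=\omega^{-k}\det\Sigma_j$, so that $\chi^2=\omega$. After twisting $\sigma$ by $\chi^{-1}$, we have $\omega=1$ and $\lambda_v=\pm1$, and $\Sigma_j$ is selfdual of determinant $1$. Its Satake parameters thus have the eigenvalue $1$.

If $\lambda_v=-1$, it follows that $\rho(c_v)$ has the eigenvalue $-1$. By (1.2), $c_v$ and $-c_v$ then have the same eigenvalues in the standard and in the spin representation, so they are conjugate in $\mathrm{Spin}_7(\mathbb C)$. Hence $\sigma$ is a cuspidal representation of $\mathrm{PGSp}_6$ with generic standard parameter, almost all of whose Satake parameters meet $\widehat G$. By [Ch, Thm. G], it is the weak lift of a cuspidal representation of $G$. $\square$

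## 3. Local results

Let $k$ be a local field of characteristic $0$. Transfer factors are normalized by the pinning of the split group and, for the compact form, by the pure inner twist given by $C$. These normalizations satisfy the product formula [Ka].

For a parameter $\varphi'$ of an endoscopic group $G'$, we write $\Theta_{\varphi'}$ for its stable standard character. A combination of characters is *locally finite* if it has finitely many terms of each level, or of each infinitesimal character when $k$ is Archimedean.

**3.1. Ordinary endoscopy.** The elliptic endoscopic groups of $G$ are $G$, $\mathrm{SO}_4$ and $\mathrm{PGL}_3$, attached to elements $s$ of order $1$, $2$ and $3$. Let $\varphi'$ be a parameter of one of them, with image $\varphi$. If the exponents of $\rho\circ\varphi$ have absolute value $<1/2$, then
$$\Theta_{\varphi'}(f^{G'})=\sum_{\pi\in\Pi_\varphi}\operatorname{tr}\eta_\pi(s)\operatorname{tr}\pi(f).\tag{3.1}$$

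For tempered $\varphi$, this is [Ta, first main theorem] if $k$ is $p$-adic, and [She] if $k$ is Archimedean. The latter includes the compact form, for which $\Pi_\varphi$ is empty unless $\varphi$ is discrete.

If $\varphi'$ is not discrete, it factors through a Levi subgroup common to $\widehat{G'}$ and $\widehat G$, whose connected center contains $s$. By parabolic descent, $\Theta_{\varphi'}$ then transfers to $\Theta_\varphi$. This gives (3.1) for non-tempered $\varphi$. Indeed, the centralizer of $\varphi$ is then connected, and the standard module is irreducible, because the exponents of the adjoint representation have absolute value $<1$ [Mu, SV].

**Lemma 3.2.** *A stable, locally finite combination of characters of $G(k)$ is a locally finite combination of the $\Theta_\varphi$.*

*Proof.* For $k$ Archimedean, see [ABV, Ch. 18]. Let $k$ be $p$-adic. By the Langlands classification and the inversion of (3.1), any locally finite combination can be written in terms of the $\Theta_\varphi$ and of the transfers of the $\Theta_{\varphi'}$, with $\varphi'$ discrete for $\mathrm{SO}_4$ or $\mathrm{PGL}_3$.

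The transfers of a cuspidal function to the three elliptic endoscopic groups can be prescribed independently [Ar96, Prop. 3.5]. So there is an $f$ with $f^G=0$ on which any one given transfer of the second kind equals $1$ and the others vanish. If the combination is stable, their coefficients are therefore zero. $\square$

**3.3. Twisted endoscopy.** Let $H=\mathrm{PGSO}_8$, let $\theta$ be a pinned triality, and set $\widetilde H=H\rtimes\theta$. We have $\widehat H=\mathrm{Spin}_8(\mathbb C)$ and $\widehat H^\theta=\widehat G$. The three $8$-dimensional representations of $\widehat H$ restrict to $1\oplus\rho$.

The elliptic endoscopic groups of $\widetilde H$ are $G$, $\mathrm{SO}_4$ and $\mathrm{SL}_3$, and the dual of the second is the subgroup of §1.2. We normalize transfer as in [MW16, I.2.4] and [Ta]. The transfer factor for $G$ is $1$, so that a stable character of $G$, viewed as a function, transfers to its composition with the norm map.

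An irreducible representation of $H(k)$ has a *standard parameter* $\xi$. This is the $8$-dimensional parameter attached by [Ar13] to its pullback to $\mathrm{SO}_8(k)$. A $\theta$-stable standard module has three extensions to $H(k)\rtimes\langle\theta\rangle$, so its twisted character is defined up to $\mu_3$. We fix one in each case.

These twisted standard characters are linearly independent. Let $D(\xi)$ be the span of those with standard parameter $\xi$, which we call its *basis*. If the exponents of $\xi$ have absolute value $<1/2$, the standard modules with parameter $\xi$ are irreducible. This holds for $\mathrm{SO}_8$ by [MW12, §2.14], [GI, Prop. B.1] and [SV], and hence for $H$. Representations unitarily induced from discrete series are multiplicity free [Ar13, §2.4], [Xu].

Write $P_\varphi$ for the twisted transfer of $\Theta_\varphi$, and $Q_{\varphi'}$ for that of $\Theta_{\varphi'}$ when $\varphi'$ is a parameter of $\mathrm{SO}_4$. We use three further results.

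**(T1)** *Descent.* If $\varphi'$ is not discrete and has image $\varphi$, then $Q_{\varphi'}=P_\varphi$. Likewise, a principal series of $\mathrm{SL}_3$ transfers to $P_\varphi$, where $\varphi$ is its parameter viewed in the common maximal torus of the two dual groups.

**(T2)** *Elliptic theory* [MW16, I.4.12, I.4.17, IV.3, XI], [MW18, §7]. The transfers of a cuspidal function to the three groups can be prescribed independently. The transfer of a stable discrete series character is a nonzero finite combination of elliptic tempered twisted characters, and transfer respects infinitesimal characters. For the elliptic inner product, transfers from different groups are orthogonal, and the twisted characters of the $\theta$-stable discrete series are orthogonal and of equal norm.

**(T3)** [Ta, first main theorem]. Let $k$ be $p$-adic and $\varphi$ tempered. There is a packet of $H(k)$ in the sense of [Xu], with standard parameter $1\oplus\rho\varphi$, whose members are $\theta$-stable. The distribution $P_\varphi$ is the sum of their twisted characters, for suitable extensions to $H(k)\rtimes\langle\theta\rangle$. Each $Q_{\varphi'}$ with $\varphi'$ above $\varphi$ is a linear combination of these characters.

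**Lemma 3.4.** *For any $\varphi$, the distribution $P_\varphi$ is a nonzero element of $D(1\oplus\rho\varphi)$ with coefficients in $\mathbb Z[\mu_3]$. They lie in $\mu_3\cup\{0\}$, except perhaps when $k=\mathbb R$ and $\varphi$ is discrete.*

*Proof.* Assume first that $\varphi$ is not discrete. Then $\Theta_\varphi$ is induced from an essentially discrete series $\tau$ of a torus or of $\mathrm{GL}_2$. The corresponding $\theta$-stable Levi subgroup $M$ of $H$ is one of
$$T,\qquad M_1=(\mathrm{GL}_2\times\mathbb G_m^3)/\mathbb G_m,\qquad M_3=\mathrm{GL}_2^3/\{(a,b,c)\in\mathbb G_m^3:abc=1\},$$
where $\theta$ permutes the three factors.

In the first two cases, the norm is the quotient morphism $M\to M/(1-\theta)Z(M)$, and we let $\sigma$ be the pullback of $\tau$. In the third case it is $(g_i)\mapsto g_1g_2g_3$, and we set $\sigma=\tau^{\otimes3}$. In each case, the character of $\tau$ transfers to the twisted character of $\sigma$.

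By descent, $P_\varphi$ is the twisted character of $\operatorname{Ind}\sigma$. For a suitable $\theta$-stable parabolic subgroup, this is a multiplicity free sum of standard modules with parameter $1\oplus\rho\varphi$. Only the $\theta$-stable summands contribute, and the generic summand is one of them.

If $\varphi$ is discrete and $k$ is $p$-adic, we apply (T3).

Let finally $\varphi$ be discrete and $k=\mathbb R$. Let $V$ be the algebraic representation of $G$ with the infinitesimal character of $\varphi$. Its character is $\pm\Theta_\varphi$ plus an integral combination of non-discrete $\Theta_{\varphi_1}$. By the twisted Weyl character formula [Ja], it transfers to the twisted character of an algebraic representation of $H$. So $P_\varphi$ is a $\mathbb Z[\mu_3]$-combination of twisted standard characters.

By (T2), $P_\varphi$ is nonzero and tempered, with regular integral infinitesimal character. The tempered representations of $H(\mathbb R)$ with this infinitesimal character are discrete series, and their standard parameter is $1\oplus\rho\varphi$. $\square$

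## 4. The two stable trace formulas

**4.1. The $\psi$-parts.** Let $\psi$ be of type $\mathrm G_2$. It determines a family of classes in $\widehat G$, hence in $\widehat H$. A subscript $\psi$ denotes the part of a discrete trace formula whose Satake parameters map to this family at almost all places. By [Ar03] and [MW16, X], we have
$$I^{G_C}_\psi(f)=S^G_\psi(f^G)+\tfrac12S^{\mathrm{SO}_4}_\psi(f^{\mathrm{SO}_4})+\tfrac13S^{\mathrm{PGL}_3}_\psi(f^{\mathrm{PGL}_3}),\tag{4.1}$$
$$I^{\widetilde H}_\psi(f)=S^G_\psi(f^G)+\tfrac12S^{\mathrm{SO}_4}_\psi(f^{\mathrm{SO}_4})+S^{\mathrm{SL}_3}_\psi(f^{\mathrm{SL}_3}).\tag{4.2}$$
These identities hold for each infinitesimal character separately, and all their terms are locally finite.

In both formulas, the coefficient of $G'$ is $|Z(\widehat{G'})|^{-1}$. For (4.2), note that twisted centralizers in $\widehat H$ are connected and that $1-\theta$ is bijective on $Z(\widehat H)$. The data therefore have no outer automorphisms, and the two factors involving $Z(\widehat H)$ in the general formula [MW16, VI.5.1] cancel. Other values are printed in [DPW]; Remark 6.3 gives a numerical check of ours.

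The left-hand sides are given by
$$I_\psi(f)=\sum_M|W(M)|^{-1}\sum_w d(w)\operatorname{tr}\big(M_P(w)I_{P,\psi}(f)\big).\tag{4.3}$$
Here $M$ runs over the classes of Levi subgroups, and $w$ runs over the Weyl group of $M$, or over its twisted Weyl set. The representation $I_{P,\psi}$ is induced from the $\psi$-part of the discrete spectrum of $M$, and $M_P(w)$ is unitary. We have $d(w)=|\det(1-w\mid\mathfrak a_M)|^{-1}$ if this determinant is nonzero, and $d(w)=0$ otherwise.

By [Ar13, Thm. 1.5.2] and §1.1 (a), the representations occurring in $I^{\widetilde H}_\psi$ have standard parameter $\xi_v:=1\oplus\psi_v$ at every place. Hence
$$I^{\widetilde H}_\psi\ \text{ lies in }D(\xi_v)\text{ at each place }v.\tag{4.4}$$
For the same reason, the term $M=H$ vanishes unless $1\boxplus\psi$ has Witt index $0$, and in that case the other terms vanish.

**Lemma 4.2.** *(i) We have $S^{\mathrm{SO}_4}_\psi=\sum b(\psi')\Theta_{\psi'}$, the sum being over the $\psi'=(A,B)$ with image $\psi$. Here $\Theta_{\psi'}=\prod_v\Theta_{\varphi'_v}$ and*
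$$b(\psi')=\begin{cases}2/|Z_B|&\text{if $\psi'$ is discrete,}\\-1/4&\text{if $B=\tau\boxplus\tau$ with $\tau$ cuspidal on $\mathrm{PGL}_2$,}\\1/16&\text{if $B=4\epsilon$ with $\epsilon^2=1$,}\\0&\text{otherwise.}\end{cases}$$

*(ii) $S^{\mathrm{PGL}_3}_\psi$ is a sum over the $\tau$ such that $\psi=1\boxplus\tau\boxplus\tau^\vee$, where either $\tau$ is cuspidal, or $\tau=3\chi$ with $\chi^3=1$. In the second case the coefficient has absolute value $1/9$.*

*(iii) $S^{\mathrm{SL}_3}_\psi$ vanishes unless $\psi=1\boxplus3\chi\boxplus3\chi^{-1}$ with $\chi^3=1$. It is then $b_3$ times a principal series character, with $|b_3|\le1/9$ if $\chi=1$, and $|b_3|\le4/9$ otherwise.*

*Proof.* (i) The representations with the family of $\psi'$ which occur in the trace formula of $\mathrm{SO}_4$, or in the transfers from its endoscopic tori, occur in restrictions of representations $\pi_1\otimes\pi_2$ of $\mathrm{GSO}_4$ [LL]. They thus lie in the packet of $\psi'$. So the corresponding stable term is a multiple $b(\psi')\Theta_{\psi'}$.

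The outer automorphism exchanges the two pairs of Lemma 1.3 (ii), so they have the same coefficient. By [Ar13, Thm. 4.1.2], the sum of the $b(\psi')$ for a given $B$ is $m_B|\pi_0(S)|^{-1}\sigma(S^0)$. Here $S$ is the centralizer of $B$ modulo $\pm1$, and $m_B$ is $1$ or $2$ according as $B$ has an orthogonal constituent of odd dimension or not.

The constant $\sigma(S^0)$ vanishes if $S^0$ has infinite center. There remain the three listed cases, where $S^0$ is $1$, $\mathrm{PGL}_2$, $\mathrm{PGL}_2^2$, and $\sigma(S^0)$ is $1$, $-1/4$, $1/16$. In these cases $\mathrm{Ad}\,\pi_1=\mathrm{Ad}\,\pi_2$ exactly when $B$ contains a character, so $m_B$ is the number of distinct pairs.

(ii) This is (4.3) for $\mathrm{PGL}_3$, whose trace formula is stable.

(iii) A cuspidal $\tau$ on $\mathrm{GL}_3$ cannot contribute, since $\tau\otimes\tau^\vee=2+\psi$ would give $\mathrm t(\tau\otimes\tau^\vee)\ge2$. There remain two kinds of terms, both with parameter $1\boxplus\chi\boxplus\chi^{-1}$.

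The first kind comes from the characters of the split torus fixed by the Coxeter elements, each with weight $1/9$. For a given $\psi$ there is one such character if $\chi=1$, and there are two otherwise. The second kind occurs when $\chi\ne1$. It comes from the trivial character of the norm one torus of the cubic field of $\chi$, through two endoscopic data with coefficient $1/9$ each. The total is stable, hence a multiple of the principal series character. $\square$

**Lemma 4.3.** *If $\psi$ has Witt index $0$, then $I^{\widetilde H}_\psi$ is a combination of products of basis elements of the $D(\xi_v)$, with coefficients in $\mu_3\cup\{0\}$.*

*Proof.* By Proposition 1.4 (i), only $M=H$ contributes. As $\theta$ has order $3$, it suffices to show that each discrete representation $\varpi$ of $H$ with the given family has multiplicity one.

By Xu [Xu, Prop. 1.6], this multiplicity is $m\,|Y(\varpi)/\alpha(\mathcal S)|$, with the following notation.

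- The factor $m$ is $1$, because $1\boxplus\psi$ has a constituent of odd dimension.
- $Y(\varpi)$ is the group of quadratic Hecke characters which fix $\varpi$ by twisting through the similitude factor.
- $\alpha(\mathcal S)$ is the group of determinants of the even-dimensional subsums of $1\boxplus\psi$.

Applying a half-spin representation gives $Y(\varpi)\subset X(\psi)$. Any $\epsilon\ne1$ in $X(\psi)$ is the determinant of the subsum $1\boxplus\epsilon$. $\square$

A $\theta$-stable semisimple class of $\widehat H$ is determined by its standard eigenvalues. So at most one basis element of $D(\xi_v)$ is spherical. Lemma 4.3 thus remains true for the distribution on $\prod_{v\in V}\widetilde H(F_v)$ obtained by taking unit functions outside a finite set $V$.

**4.4. An auxiliary parameter.** Let $\varphi'$ be a discrete parameter of $\mathrm{SO}_4$ over a local field $k$. It is given by two discrete series of $\mathrm{GL}_2(k)$ with inverse central characters, which we may take of finite order.

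Choose a number field with a place $v$ of completion $k$, all of whose other Archimedean places are complex, and a finite place $u\ne v$. By limit multiplicities [Cl], the two discrete series are the components at $v$ of cuspidal representations $\pi_1,\pi_2$ with inverse central characters, such that $\pi_{1,u}$ is Steinberg and $\pi_{2,u}$ is supercuspidal.

The resulting $(A,B)$ has $A_u$ and $B_u$ irreducible. So $A$ and $B$ are cuspidal, and $\psi=A\boxplus B$ has Witt index $0$ and $|S_\psi|=2$. Formula (4.2) reads
$$I^{\widetilde H}_\psi(f)=S^G_\psi(f^G)+\tfrac12\prod_wQ_{\varphi'_w}(f_w).\tag{4.5}$$

**Lemma 4.5.** *If $\varphi'$ has image $\varphi$, then $Q_{\varphi'}\in D(1\oplus\rho\varphi)$.*

*Proof.* By (T1) and Lemma 3.4, we may assume that $\varphi'$ is discrete. In (4.5), all the linear forms $Q_{\varphi'_w}$ are nonzero. By (T2), we may choose $f_u$ with $f_u^G=0$ and $Q_{\varphi'_u}(f_u)\ne0$. We conclude by (4.4). $\square$

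**Proposition 4.6.** *Let $\psi$ be of type $\mathrm G_2$, with $S^G_\psi\ne0$. Then each $\psi_v$ has the form $\rho\circ\varphi_v$, and $S^G_\psi=c\,\Theta_\psi$ for a scalar $c$, where $\Theta_\psi=\prod_v\Theta_{\varphi_v}$.*

*Proof.* Fix an infinitesimal character and a large finite set $V$ of places, and take unit functions outside $V$. Applying Lemma 3.2 at each place of $V$, we write
$$S^G_\psi=\sum_{(\varphi_v)}a((\varphi_v))\prod_{v\in V}\Theta_{\varphi_v}.$$
Its twisted transfer is $\sum a((\varphi_v))\prod P_{\varphi_v}$. This sum is again locally finite. Indeed, there are only finitely many elliptic tempered twisted characters of a given level, and in the proof of Lemma 3.4 the level of $\sigma$ bounds that of $\tau$.

All the other terms of (4.2) lie in $\bigotimes_{v\in V}D(\xi_v)$, by (4.4), (T1) and Lemmas 4.2 and 4.5. By Lemma 3.4 and Griess's theorem, distinct tuples $(\varphi_v)$ give nonzero elements of distinct, linearly independent spaces $\bigotimes D(1\oplus\rho\varphi_v)$. So the only tuple that can occur is the one with $\rho\varphi_v=\psi_v$ for all $v\in V$. Its coefficient does not change when $V$ grows. $\square$

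The next result is our substitute for exact twisted character identities.

**Proposition 4.7.** *Let $\varphi$ be a local parameter of $G$, and set $\xi=1\oplus\rho\varphi$. There is a linear form $\ell$ on $D(\xi)$ such that:*

*(a) $\ell(P_\varphi)=1$;*

*(b) $\ell(Q_{\varphi'})=0$ for each discrete $\varphi'$ above $\varphi$;*

*(c) $\sum_x|\ell(x)|\le1$, the sum being over the basis of $D(\xi)$.*

*Proof.* Write $P_\varphi=\sum a_xx$. By Lemma 3.4, each nonzero $a_x$ satisfies $|a_x|\ge1$. If there is no discrete $\varphi'$ above $\varphi$, we take a multiple of one coordinate.

If $\xi$ has Witt index $0$, then $\varphi$ is discrete and the basis consists of discrete series. We take $\ell=\langle\,\cdot\,,P_\varphi\rangle/\langle P_\varphi,P_\varphi\rangle$. By (T2), this form satisfies (b), and $\sum|\ell(x)|=\sum|a_x|/\sum|a_x|^2\le1$.

In the remaining case there is exactly one discrete $\varphi'$ above $\varphi$, by Lemma 1.6. Globalize it as in §4.4, and write $S^G_\psi=c\,\Theta_\psi$. The packet $\Pi_{\varphi_u}$ has two elements, with $\eta(s_u)=\pm1$. Taking $\eta$ trivial at the other places, (4.1) shows that $c+\frac12$ and $c-\frac12$ are multiplicities. So $c\in\frac12+\mathbb Z_{\ge0}$.

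No $\varphi_w$ is a real discrete parameter, since for those $1\oplus\rho\varphi_w$ has Witt index $0$. By Lemma 3.4, we may therefore rescale the bases by elements of $\mu_3$ so that each $P_{\varphi_w}$ has coefficients in $\{0,1\}$.

The irreducible constituents of $\xi_u$ have dimensions $1,3,4$. Its packet for $\mathrm{SO}_8$ thus has two elements, and the packet in (T3) has at most two. As $P_{\varphi_u}$ and $Q_{\varphi'_u}$ are nonzero and orthogonal, we get
$$P_{\varphi_u}=x_1+x_2,\qquad Q_{\varphi'_u}=\kappa(x_1-x_2),\qquad\kappa\ne0.$$

Choose a basis element at each $w\ne u$, spherical for almost all $w$. Let $p\in\{0,1\}$ and $q$ be the products of the corresponding coefficients of the $P_{\varphi_w}$ and of the $Q_{\varphi'_w}$. By (4.5) and Lemma 4.3,
$$cp+\tfrac12\kappa q\quad\text{and}\quad cp-\tfrac12\kappa q\quad\text{lie in }\mu_3\cup\{0\}.$$
A choice with $p=1$ gives $2c\le2$, so $c=\frac12$. The two numbers therefore have sum $p$. If $p=0$, both vanish, and $q=0$. If $p=1$, they are $0$ and $1$, and $\kappa q=\pm1$.

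Now let the choice vary at $v$ alone. We see that $Q_{\varphi'}$ has the same support as $P_\varphi$, and that its nonzero coefficients are equal up to sign. By (T2) it is not proportional to $P_\varphi$, so both signs occur. We take for $\ell$ the average of two coordinates at which the signs are opposite. $\square$

**4.8. The test function.** Let $\psi$ be such that all the $\varphi_v$ exist, and let $V$ be a large finite set of places. For $v\in V$, choose $f_v$ such that evaluation at $f_v$ induces on $D(\xi_v)$ a form $\ell$ as in Proposition 4.7. Take unit functions outside $V$. For this $f$, formula (4.2) becomes
$$I^{\widetilde H}_\psi(f)=c+\tfrac12\sum_{\psi'}e(\psi')b(\psi')+b_3.\tag{4.6}$$
Here $e(\psi')$ is $0$ if some $\varphi'_v$ is discrete, and $1$ otherwise. We set $b_3=0$ when $\mathrm{SL}_3$ does not contribute.

By property (c), a combination of products of basis elements whose coefficients have absolute value $\le1$ takes at $f$ a value of absolute value $\le1$.

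## 5. Proof of Theorem A: the case of Witt index $0$

Let $\psi$ have Witt index $0$. Neither the proper Levi subgroups nor $\mathrm{PGL}_3$ and $\mathrm{SL}_3$ contribute to (4.1) or (4.2). By Lemmas 1.5 and 4.2,
$$\operatorname{tr}\big(f\mid L^2_\psi(G_C)\big)=S^G_\psi(f^G)+\frac1{|S_\psi|}\sum_{s\ne1}\Theta_{\psi'_s}(f^{\mathrm{SO}_4}).$$

The parameters $\varphi_v$ exist. If $S_\psi\ne1$, this is Lemma 1.5. If $S_\psi=1$, Theorem 2.1 shows that $S^G_\psi\ne0$, and Proposition 4.6 applies.

Write $S^G_\psi=c\,\Theta_\psi$, and set $\delta=c-|S_\psi|^{-1}$. This number does not depend on $C$. By (3.1), the representations in $L^2_\psi(G_C)$ lie in $\otimes'_v\Pi_{\varphi_v}$, and such a $\pi$ has multiplicity
$$m_\psi(\pi)+\delta\,d(\pi),\qquad\text{where }d(\pi)=\prod_v\dim\eta_{\pi_v}.$$
The number $m_\psi(\pi)$ is the dimension of the $S_\psi$-invariants in $\otimes_v\eta_{\pi_v}$, so it is an integer between $0$ and $d(\pi)$. We have to prove that $\delta=0$.

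Take $C$ split. Choosing all the $\eta_{\pi_v}$ trivial shows that $\delta\in\mathbb Z$. If $\delta\le-1$, no multiplicity is positive, which contradicts Theorem 2.1. So $\delta\ge0$.

On the other hand, all the $b(\psi'_s)$ are positive. So (4.6) and Lemma 4.3 give $c\le|I^{\widetilde H}_\psi(f)|\le1$. Hence $\delta<1$, and $\delta=0$. $\square$

## 6. Proof of Theorem A: the remaining cases

Assume now that $\psi$ does not have Witt index $0$.

Suppose $C$ is not split, and let $v$ be a place where it is definite. The parameter $\psi$ contains either a subsum $\mu\boxplus\mu^\vee$ or a symplectic constituent. In both cases $\Lambda^2\psi_v$ has nonzero invariants (use [Ar13, Thm. 1.4.2] in the second). So $\psi_v$ does not come from a discrete parameter of $G(\mathbb R)$. By (3.1), Lemma 4.2 and Proposition 4.6, the right-hand side of (4.1) vanishes. Thus $L^2_\psi(G_C)=0$. This agrees with both parts of the theorem, as the packet at $v$ is empty.

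Suppose $C$ is split. If $\psi=1\boxplus\tau\boxplus\tau^\vee$ with $\tau$ cuspidal, then $\det\tau=1$ by Proposition 1.4 (iii), and the statement is the second main theorem of [Ta].

We may thus assume that $\psi$ is not discrete. We shall show that every multiplicity is $<1$.

Let $\alpha_G$ and $\alpha_H$ be the sums of the weights $|W(M)|^{-1}d(w)$ in (4.3), for $G$ and for $\widetilde H$. The sums are over the triples $(M,\sigma,w)$, where $M$ is proper, $\sigma$ is a discrete representation of $M$ with the given family, and $w$ fixes $\sigma$. Each such $M$ is a quotient of a product of general linear groups by a split torus. As $\psi$ is generic, $\sigma$ is cuspidal and has multiplicity one, and $\operatorname{Ind}\sigma$ is multiplicity free.

**Lemma 6.1.** *We have $\alpha_G\le1/4$. We have $\alpha_H=137/432$ if $\psi=7\cdot1$, and $\alpha_H\le1/4$ otherwise. If $\psi=1\boxplus3\chi\boxplus3\chi^{-1}$ with $\chi$ of order $3$, then $\alpha_H\le1/9$.*

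*Proof.* A conjugacy class of pairs $(M,\sigma)$ contributes the average of $d(w)$ over the $w$ which fix $\sigma$. We check that at most one class contributes, and we bound this average.

*The group $G$.* If $M=\mathrm{GL}_2$, then $\sigma$ must be selfdual, and the average is $1/4$. According to the choice of $M$, we have
$$\psi=2\sigma\boxplus\mathrm{Ad}\,\sigma\qquad\text{or}\qquad\psi=2\sigma\boxplus2\det\sigma\boxplus1.\tag{6.1}$$
So $\psi$ determines $(M,\sigma)$.

If $M$ is the torus, then $\psi$ is a sum of characters, and it determines the Weyl orbit of $\sigma$ by Griess's theorem. The $w$ with $d(w)\ne0$ are the rotations of order $2,3,6$, for which $d(w)$ is $\frac14,\frac13,1$. Those of order $6$ fix only $\sigma=1$. The average is $35/144$ if $\sigma=1$, and at most $2/9$ otherwise.

*The space $\widetilde H$.* The proper Levi subgroups conjugate to their image under $\theta$ are $T$, $M_1$, $M_3$ and the one of type $A_2$. The last would give $\psi=1\boxplus\tau\boxplus\tau^\vee$ with $\tau$ cuspidal, which is excluded.

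For $M_3$, the twisted Weyl set has two elements, acting by $\pm1$ on the line $\mathfrak a_M$. For $M_1$, it consists of the eight signed $3$-cycles lying over a given $3$-cycle. In both cases, an element $w$ with $d(w)\ne0$ has $d(w)=\frac12$, its cube acts by $-1$ on $\mathfrak a_M$, and $w^4$ is conjugate to $\theta$.

Suppose such a $w$ fixes $\sigma$. Multiplication by $w^3$ exchanges the elements with $d=\frac12$ and those with $d=0$, so the average is $1/4$. Moreover, we may assume that $\sigma$ is $\theta$-stable. It then comes from a selfdual cuspidal representation of $\mathrm{GL}_2$, as in the proof of Lemma 3.4, and (6.1) shows that the class is unique.

For $T$, view $\sigma$ as a morphism $W_F\to\widehat H$. Its standard and half-spin representations are all $1\oplus\psi$, so each has a nonisotropic fixed vector. Hence $\sigma$ is conjugate into $\mathrm{Spin}_7(\mathbb C)$, and then into $\widehat G$, as in the proof of [Ch, Thm. A]. By Griess's theorem its Weyl orbit is unique.

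Among the $192$ elements of the twisted Weyl set, those without the eigenvalue $1$ are as follows [DM].

| characteristic polynomial | $t^4-t^2+1$ | $(t^2-t+1)^2$ | $(t+1)(t^3+1)$ | $(t^2+t+1)^2$ |
|---|---|---|---|---|
| number | $48$ | $8$ | $16$ | $8$ |
| $\det(1-w)$ | $1$ | $1$ | $4$ | $9$ |

The average for $\sigma=1$ is $(56+4+\frac89)/192=137/432$. A character fixed by $w$ is killed by $\det(1-w)$, which gives the two other bounds. $\square$

**6.2. End of the proof.** Let $\beta^+$ and $\beta^-$ be the sums of $\frac12|b(\psi')|$ over the $\psi'$ with image $\psi$ for which $b(\psi')$ is positive, respectively negative. Let $\gamma$ be $\frac13$ times the sum of the absolute values of the coefficients of $S^{\mathrm{PGL}_3}_\psi$.

If $\alpha_G,\alpha_H,\beta^\pm,\gamma$ and $b_3$ all vanish, then $S^G_\psi=0$ by (4.6), and $L^2_\psi(G)=0$.

Otherwise, the lists above show that $\psi$ contains a subsum $\mu\boxplus\mu^\vee$ with $\dim\mu\le2$. So no $\psi_v$ has the form $1\oplus\tau\oplus\tau$ with $\tau$ irreducible, and all the $\eta_{\pi_v}$ have dimension $1$. Set $c=0$ if $S^G_\psi=0$. By §4.8,
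$$\operatorname{Re}c\le\alpha_H+\beta^-+|b_3|.$$
Comparing the coefficients of an irreducible $\pi$ in (4.1), we find that its multiplicity $m$ in $L^2_\psi(G)$ satisfies
$$m\le\alpha_G+\alpha_H+\beta^++2\beta^-+\gamma+|b_3|.$$
By Lemma 4.2, there are five cases, which exclude each other.

*Case 1: no proper endoscopic group contributes.* Then $m\le\frac14+\frac14$.

*Case 2: $\psi$ is the image of a discrete $(A,B)$.* This pair is unique by Lemma 1.6. The constituents of $\psi$ are orthogonal and have multiplicity $\le2$, so there is no other endoscopic term. If $|Z_B|=2$, then either $B$ is cuspidal, or $B=\epsilon\boxplus A\otimes\epsilon$ with $A$ cuspidal. In both situations $\psi$ would be discrete. Hence $|Z_B|\ge4$, so $\beta^+\le\frac14$ and $m\le\frac34$.

*Case 3: $\psi$ is $2\tau\boxplus\mathrm{Ad}\,\tau$ or $2\tau\boxplus3\cdot1$, with $\tau$ cuspidal on $\mathrm{PGL}_2$.* The only endoscopic term gives $\beta^-=\frac18$, so $m\le\frac34$.

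*Case 4: $\psi=3\cdot1\boxplus4\epsilon$ with $\epsilon^2=1$.* Then $m\le\frac14+\frac{137}{432}+\frac1{32}+\frac1{27}+\frac19<1$.

*Case 5: $\psi=1\boxplus3\chi\boxplus3\chi^{-1}$ with $\chi$ of order $3$.* Then $m\le\frac14+\frac19+\frac2{27}+\frac49<1$.

In every case $m=0$, and Theorem A is proved. $\square$

**Remark 6.3.** For $\psi=7\cdot1$ all the intertwining operators act trivially, and $c$ can be computed in two ways. Formula (4.1) gives $\frac{35}{144}-\frac1{32}-\frac1{27}$, and formula (4.2) gives $\frac{137}{432}-\frac1{32}-\frac19$. Both equal $\frac{151}{864}$.

## 7. Proof of Corollaries B and C

A residual representation has a cuspidal support with nonzero real exponents. By §1.1 (a), it cannot have a generic parameter. So $L^2_\psi(G_C)$ is cuspidal. A cuspidal $\psi$ of type $\mathrm G_2$ is selfdual of odd dimension, hence has Witt index $0$, and $S_\psi=1$. Corollary B follows.

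Let $\pi$ be a globally generic cuspidal representation of $G$. By [GRS], either it has a cuspidal generic theta lift to $\mathrm{PGSp}_6$, or it comes from a cuspidal representation of $\mathrm{PGL}_3$. So it has a generic parameter $\psi$, by [CKPS] in the first case. By Theorem A (i), $\psi$ is discrete. Each local packet has a single generic member, the one with $\eta$ trivial [GS, She]. Theorem A (ii) then gives $m_\psi(\pi)=1$, as well as the uniqueness assertion. $\square$

**Example 7.1.** Let $F=\mathbb Q$, let $C$ be definite, and let $\psi$ have Witt index $0$ and level one, with weights $0,\pm u,\pm v,\pm(u+v)$ for integers $0<u<v$. The global packet has a single element $\pi$. If $\psi$ is cuspidal, then $\pi$ occurs with multiplicity one.

Let now $\psi=\mathrm{Ad}\,\pi_1\boxplus\pi_1\boxtimes\pi_2$, where $\pi_1$ and $\pi_2$ are generated by cuspidal eigenforms of weights $a+1$ and $b+1$. The simple roots are all noncompact for the generic discrete series, and all compact for $G_C(\mathbb R)$. So $\eta_{\pi_\infty}$ is the half-sum of the positive roots of $\widehat G$, restricted to the $2$-torsion of a maximal torus. Modulo $2$, this is the weight of $\rho$ which corresponds to $v$. Hence $\pi$ is automorphic if and only if $a=v$, that is, $a<b<3a$. These are the multiplicities of tempered representations which enter the conjectural count of [CR, §8].
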